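\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hopf}{Theorem (Hopf)}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Return of mass and the Hopf dichotomy]{Return of mass and failure of the Hopf dichotomy for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1939 E. Hopf proved that the geodesic flow of a complete surface with pinched negative curvature is either ergodic or completely dissipative for the Liouville measure, provided that the derivative of the curvature is bounded. We prove that his theorem is false without the last hypothesis. We construct a smooth complete surface with pinched negative curvature whose geodesic flow is conservative, has no ergodic component of positive measure, and has zero entropy. On a second surface the conservative and the dissipative parts both have positive measure. We also construct simply connected surfaces, with curvature as close to $-1$ as we wish, on which almost every geodesic is determined by one of its endpoints. The main tool is a way of sending back a prescribed part of the mass that escapes from a compact set, while keeping the curvature pinched.
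\end{abstract}

\maketitle

\section{Introduction}

Two negative bounds on the curvature make a geodesic flow uniformly hyperbolic, whether or not the manifold is compact. On a closed manifold this is enough to control the statistics of almost every geodesic \cite{Ho1,An}. On a noncompact one mass may escape, and a basic problem is to find out how much of the compact theory survives. The first answer is the following dichotomy \cite{Ho1,Ho2}.

\begin{hopf}
Let $M$ be a complete connected smooth surface whose curvature $K$ lies between two negative constants. Assume that $|\nabla K|$ is bounded. Then, with respect to the Liouville measure, either the geodesic flow is conservative and ergodic, or almost every geodesic leaves every compact set forever in both directions.
\end{hopf}

The dichotomy has been extended to many invariant measures that are equivalent to a product on the boundary at infinity \cite{Su,Ka,Ro,PPS}. For the Liouville measure such a product structure has to be proved, and this is where the bound on $\nabla K$ is used. The same bound is a standing hypothesis in the work of Riquelme and Velozo on escape of mass and entropy \cite{RV}, which is our starting point, and in Riquelme's proof of the Pesin formula \cite{Ri}. It makes the geometric potential H\"older continuous \cite[Chapter 7]{PPS}. Ballmann, Brin and Burns \cite{BBB} showed that without it the horocycle distributions need not be H\"older continuous. Their examples obstruct Hopf's proof, but they do not contradict his conclusion. The ergodicity of the Liouville measure under pinching alone is recorded as open in the recent paper \cite{DT}.

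Our first goal is to show that the conclusion itself fails.

\begin{theorem}\label{thm:main}
There exists a complete connected $C^\infty$ surface $M$ with $-5\le K\le -10^{-9}$ whose geodesic flow has the following properties with respect to the Liouville measure.
\begin{enumerate}
\item It is conservative.
\item It is not ergodic on any invariant set of positive measure.
\item For every compact smooth curve in $M$, the first return map to the set of unit vectors crossing the curve has zero entropy.
\end{enumerate}
\end{theorem}

Thus almost every geodesic of $M$ is recurrent, and yet there are uncountably many ergodic components. Entropy of return maps is the usual notion of entropy in infinite measure \cite{Kr}. Property (3) holds although the unstable direction is expanded at a uniform rate along every orbit. The dichotomy also fails in the only other possible way.

\begin{theorem}\label{thm:mixed}
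There exists a complete connected $C^\infty$ surface with $-5\le K\le -10^{-9}$ for which the conservative and the dissipative parts of the geodesic flow both have positive Liouville measure.
\end{theorem}

Our second goal concerns the horocycle foliations. We prove that they can fail to be absolutely continuous in the strongest sense, and that no amount of pinching prevents this.

\begin{theorem}\label{thm:plane}
For every $\eps>0$ there exists a complete simply connected $C^\infty$ surface $X$ with $|K+1|\le\eps$ on which the backward endpoint of Liouville almost every geodesic is a measurable function of its forward endpoint. In particular, there is a subset of $T^1X$ of full measure that meets every strong stable leaf in at most one point.
\end{theorem}

The first two theorems come from Proposition \ref{prop:return}. Take any measurable set of geodesics that escape from a compact part of a surface with funnels. The proposition says that the surface can be changed far away so that a fixed proportion of these geodesics come back, and almost no others do. We first sort the geodesics by many small perturbations, until the chosen ones and the others end in different parts of the boundary at infinity. We then place a mirror in front of the chosen ones. The difficulty is that the sorted beams are arbitrarily thin, whereas neither the curvature bounds nor the proportion reflected may depend on their thickness. Our mirror cuts the beams into a Cantor-like family of channels of low curvature, and recombines the pieces in a different order.

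Related pathologies are classical in $C^1$ dynamics: horseshoes of positive measure \cite{Bo}, Anosov foliations that are not absolutely continuous \cite{RY}, and nonergodic expanding maps preserving Lebesgue measure \cite{Qu}. A foliation as in Theorem \ref{thm:plane} goes back to Katok \cite{Mi}. Those constructions act freely on phase space, whereas a change of metric near a point acts on all directions at once. Our final induction is in the spirit of cutting and stacking, and of the approximation method of \cite{AK}.

Section \ref{prelim} fixes notation. Section \ref{tech} reduces the geometry to a second order differential equation and constructs the equation used in the mirror. Section \ref{sort} is devoted to sorting and to Theorem \ref{thm:plane}. The mirror is built in Section \ref{return}, and Theorems \ref{thm:main} and \ref{thm:mixed} are proved in Section \ref{erg}. Section \ref{final} collects some consequences and limitations.

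\section{Preliminaries}\label{prelim}

\subsection{Liouville measure and flux}
Geodesics are oriented, and $\iota\gamma$ denotes the reverse of $\gamma$. A set of geodesics is \emph{symmetric} if it is invariant under $\iota$. Consider a curve with arclength $x$, and let $u$ be the tangential component of a unit vector crossing it. The measure $\frac12\,dx\,du$ on such vectors is the \emph{flux}. It is preserved by the maps that the geodesic flow induces between curves. We normalize the Liouville measure $\cL$ to be the product of flux and time. If a set $A$ of geodesics meets a cross section exactly once, then the flux of the intersection does not depend on the section. We call it the flux of $A$ and denote it by $|A|$.

\subsection{The hyperbolic plane}
Let $\HH$ be the upper half-plane, with coordinate $\zeta$. For a closed arc $J\subset\partial\HH$, let $H_J$ be the closed half-plane whose ideal boundary is $J$. The geodesic going from $\xi$ to $\eta\in\R$ is determined by $\eta$ and $\sigma=1/(\xi-\eta)$, and the flux is
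$$\frac{d\xi\,d\eta}{(\xi-\eta)^2}=d\sigma\,d\eta .$$

A \emph{frame} is an isometric identification of a hyperbolic plane with $\HH$. It gives Fermi coordinates $(s,x)$ around the geodesic from $\infty$ to $0$, defined by $|\zeta|=e^{-s}$ and $\tanh x=\operatorname{Re}\zeta/|\zeta|$. In these coordinates the metric is $\cosh^2x\,ds^2+dx^2$. To a geodesic from $\xi$ to $\eta$ we attach the numbers $p=1/\xi$ and $q=\eta$. Its equation is $(1+pq)\tanh x=pe^{-s}+qe^s$. Let $u$ be the $x$-component of its velocity. Where $s$ increases and $r=|x|+|u|$ is small, or equivalently where $|p|e^{-s}+|q|e^s$ is small, we get
\begin{equation}\label{eq:pq}
x=pe^{-s}+qe^{s}+O(r^3),\qquad u=-pe^{-s}+qe^{s}+O(r^3).
\end{equation}

\subsection{Surfaces with funnels}

\begin{definition}
A complete connected smooth surface $M$ is \emph{admissible} if $-5\le K\le-10^{-9}$ and if $M$ is the interior of a compact surface with nonempty boundary $\partial M$, each point of which has a neighbourhood isometric to a hyperbolic half-plane $H_J$ together with its arc $J$. A \emph{core} of $M$ is the complement of finitely many such open half-planes whose open arcs cover $\partial M$.
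\end{definition}

The plane $\HH$ is admissible. Cores are compact, and every compact set lies in a core. A geodesic that enters a half-plane never leaves it. Hence a geodesic meets a core $D$ in a connected set. An admissible surface satisfies the hypotheses of Hopf's theorem and its flow has wandering open sets, so almost every geodesic has both ends on $\partial M$. We denote by $\cG(D)$ the set of such geodesics that meet the interior of $D$. It has finite flux, and we identify its elements with the \emph{segments} that they cut on $D$.

A geodesic of $M$ that enters a hyperbolic half-plane $H_J$ coincides there with a geodesic of $\HH$. We call the endpoints $(\xi,\eta)$ of the latter its \emph{coordinates}. For a closed arc $I\subset\partial\HH$, the \emph{box} $I\times J$ is the set of geodesics entering $H_J$ with $\xi\in I$.

\section{Some technical results}\label{tech}

\subsection{From equations to metrics}
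Near the axis of a frame, geodesics are governed by the equation $y''=y$. We show that other equations can be obtained by changing the metric in a thin tube. We say that a function $F(s,y)$ has \emph{slopes in} $[\alpha,\beta]$ if all its difference quotients in $y$ lie in that interval.

\begin{lemma}\label{lem:real}
Let $0<\alpha<1<\beta$ and $0<\eps\le\alpha/2$. There are $C,r_0>0$ with the following property. Let $F:[s_0,s_1]\times\R\to\R$ be continuous, with slopes in $[\alpha,\beta]$. Let $Z:[s_0,s_1]\to[1,\infty)$ be continuous, with $|F(s,0)|\le Z(s)$. Let $w>0$ satisfy $wZ\le r_0$. Then there is a smooth metric on $\HH$ such that
\begin{enumerate}
\item it is $2$-bi-Lipschitz to the hyperbolic metric, and equal to it outside a compact subset of $\{s_0<s<s_1,\ |x|<CwZ(s)\}$;
\item its curvature lies in $[-\beta-\eps,-\alpha+\eps]$;
\item in the variables $(y,z)=(x,u)/w$, and as long as $|y|,|z|\le Z(s)$, the geodesics with $s$ increasing satisfy
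$$\frac{dy}{ds}=z+e_1,\qquad \frac{dz}{ds}=F(s,y)+e_2,\qquad \int(|e_1|+|e_2|)\,ds\le Cw^2\int_{s_0}^{s_1}Z^3\,ds .$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $|y|\le Z(s)$ put $\psi(s,y)=\int_0^y(F(s,t)-t)\,dt$. Continue $\psi(s,\cdot)$ by its tangent lines at $\pm Z(s)$, and multiply it by a cutoff at scale $C'Z(s)$. Outside $[-Z,Z]$ we then have $|\psi_{yy}|=O(1/C')\le\eps/2$, if $C'$ is large. Thus $1+\psi_{yy}\in[\alpha-\eps/2,\beta+\eps/2]$ almost everywhere. Now multiply $\psi$ by a function of $s$ with values in $[0,1]$ that vanishes near $s_0$ and $s_1$, and mollify. This preserves the bounds on $\psi_{yy}$. The resulting change in $\psi_y$ can be made arbitrarily small in the norm $\int\sup_y|\cdot|\,ds$.

Consider the metric $f^2ds^2+dx^2$, where $f=\cosh x+w^2\psi(s,x/w)$. On the support of the perturbation its curvature is
$$-f_{xx}/f=-(1+\psi_{yy})+O(w^2Z^2).$$
This gives (1) and (2) for small $r_0$. The geodesic equations are
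$$\frac{dx}{ds}=\frac{fu}{\sqrt{1-u^2}},\qquad \frac{du}{ds}=f_x\sqrt{1-u^2}.$$
Since $f=1+O(w^2Z^2)$ and $f_x=w(y+\psi_y)+O(w^3Z^3)$, we obtain (3).
\end{proof}

We say that this metric \emph{realizes $F$ at scale $w$}.

\subsection{An equation that recombines thin beams}\label{ss:eq}
Put $a=10^{-4}$. Fix a number $T_0$ and a smooth function $U:\R\to[a,1]$ with the following properties. It equals $1$ on $[-1,0]$ and $a$ outside $[-3,T_0]$, it is nonincreasing on $[0,\infty)$, and
$$a^2/4\le U'+U^2\le 2 .$$
For this it is enough that $-3a^2/4\le U'\le1$, which is possible when $T_0$ is large. Given a large even integer $k$, define
$$m=2^k,\qquad S=40k+T_0,\qquad \varphi(s)=\exp\int_0^sU(t+S)\,dt,\qquad \kappa=\varphi''/\varphi .$$
From now on $C$ and $c$ denote positive constants independent of $k$. We have $ce^{as}\le\varphi(s)\le e^{as}$ for $s\le0$. Moreover $\kappa\in[a^2/4,2]$ everywhere, $\kappa\le1$ on $[-S,0]$, and $\kappa=a^2$ outside $[-S-3,-40k]$. The last interval has bounded length. Hence every solution of $y''=\kappa y$ satisfies
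\begin{equation}\label{eq:growth}
\|y\|_s\le Ce^{a|s-s'|}\|y\|_{s'},\qquad\text{where }\|y\|_s=|y(s)|+|y'(s)|.
\end{equation}
For $\omega\in\{-1,1\}^k$ let $b_\omega=\sum_{l=1}^k\omega_le^{20l}$. If $l$ is the largest index at which $\omega$ and $\tilde\omega$ differ, then
\begin{equation}\label{eq:cantor}
e^{20l}\le|b_\omega-b_{\tilde\omega}|\le3e^{20l}.
\end{equation}
The \emph{gate} $\omega$ is the set of values $(y,y')$, at $s=-S$, of the functions $y=pe^{-s}+qe^s$ with
\begin{equation}\label{eq:gate}
|p-b_\omega|\,e^{S}\le C_0e^{aS},\qquad |q|\,e^{-S}\le C_0me^{-aS}.
\end{equation}
The $m$ gates have total area of order $m^2$. The next proposition connects a fixed proportion of this area to its mirror image at $s=S$.

\begin{proposition}\label{prop:ode}
There is $C_0$ such that the following holds for all large even $k$. There exist a continuous function $F$ on $[-S,S]\times\R$, even in $s$, with slopes in $[a^2/4,4]$ and $|F(s,0)|\le Ce^{60k}$, and a set $\mathcal Y$ of solutions of $y''=F(s,y)$, such that
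\begin{enumerate}
\item the initial data of $\mathcal Y$ at $s=0$ form an open set of area at least $cm^2$;
\item every $y\in\mathcal Y$ satisfies $\|y\|_s\le Ce^{60k}$ on $[-S,S]$, and each of the functions $y(s)$ and $y(-s)$ passes through a gate at $s=-S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prescribe $m^2$ curves, choose $F$ so that they are approximate solutions, and show that nearby solutions separate from them only at the slow rate $a$.

\medskip\noindent\underline{Step 1:} \emph{The curves.}
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, with $|\chi'|\le2$ and $|\chi''|\le10$. Put $\chi_l(s)=\chi(s+10l)$. For $\pi=(\omega,\omega')$ define
$$Y_\omega(s)=b_\omega e^s+\varphi(s)\sum_{l=1}^k\omega_l2^l\chi_l(s),\qquad X_\pi(s)=Y_\omega(s)+Y_{\omega'}(-s).$$
Replacing $s$ by $-s$ exchanges $\omega$ and $\omega'$. We therefore work with $s=-\tau\in[-S,0]$ unless otherwise stated. There $X_\pi=Y_\omega+b_{\omega'}e^{-s}$. Put $X^0_\pi=b_\omega e^s+b_{\omega'}e^{-s}$ and
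$$V_\pi=X_\pi''-\kappa X_\pi=(1-\kappa)X_\pi^0+\sum_l\omega_l2^l(2\varphi'\chi_l'+\varphi\chi_l'').$$
The $l$-th term of the last sum vanishes unless $10l\le\tau\le10l+1$. In that case $\kappa=a^2$, and the term is at most $14\cdot2^l\le e^{20l+s}/100$ in absolute value. Also, $\chi_l(s)=0$ unless $l\le\tau/10$. Thus, with $E=Ce^{\tau/10}$,
\begin{equation}\label{eq:E}
|X_\pi-X^0_\pi|\le E,\qquad |V_\pi-(1-\kappa)X_\pi|\le(1-\kappa)E .
\end{equation}

Let $\pi=(\omega,\omega')$ and $\tilde\pi=(\tilde\omega,\omega')$ have the same second entry. Suppose that $b_\omega>b_{\tilde\omega}$, and let $l$ be as in \eqref{eq:cantor}. Then
\begin{equation}\label{eq:same}
X_\pi-X_{\tilde\pi}\ge e^{20l+s},\qquad 0\le V_\pi-V_{\tilde\pi}\le3e^{20l+s}.
\end{equation}
The second statement holds because the coefficient of $\omega_j$ in $V_\pi$ is within two percent of $(1-\kappa)e^{20j+s}$. For the first, note that $(b_\omega-b_{\tilde\omega})e^s\ge\frac32e^{20l+s}$. If $\chi_l(s)=1$, the remaining terms have a nonnegative sum, because $2^l>\sum_{j<l}2^j$. If $\chi_l(s)<1$, then $\tau\le10l+1$ and their sum is at least $-2^{l+1}\ge-\frac12e^{20l+s}$.

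\medskip\noindent\underline{Step 2:} \emph{The equation.}
We use a one-sided form of McShane's extension formula \cite{Mc}. Let
$$G(s,y)=\min_\pi\big(V_\pi(s)+3\max\{y-X_\pi(s),0\}\big),\qquad F(s,y)=\kappa(s)y+G(s,y),$$
and extend $F$ evenly to $[-S,S]$. The function $G$ has slopes in $[0,3]$, so $F$ has slopes in $[a^2/4,4]$. The quantities $\|X_\pi\|_s$, $|V_\pi|$ and $|F(s,0)|$ are at most $Ce^{60k}$.

Consider the defect $d_\pi=X_\pi''-F(s,X_\pi)=V_\pi-G(s,X_\pi)\ge0$. We claim that, for every $\pi$ and every integer $n\ge0$,
\begin{equation}\label{eq:defect}
\int_{[n,n+1]\cap[0,S]}d_\pi(-\tau)\,d\tau\le Ce^{-n/2}.
\end{equation}
If $d_\pi>0$, then some $\tilde\pi=(\tilde\omega,\tilde\omega')$ satisfies $V_\pi-V_{\tilde\pi}>3\max\{X_\pi-X_{\tilde\pi},0\}$. By \eqref{eq:same}, every such $\tilde\pi$ has $\tilde\omega'\ne\omega'$. By \eqref{eq:E}, it has $|X_\pi-X_{\tilde\pi}|\le2E$ and $V_\pi-V_{\tilde\pi}\le4E$. In particular $d_\pi\le4E$, which proves \eqref{eq:defect} for bounded $n$.

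Let $n$ be large and $\tau\in[n,n+1]$. Put $A=b_\omega-b_{\tilde\omega}$ and $A'=b_{\omega'}-b_{\tilde\omega'}$, so that $|A'|\ge1$. The inequality $|X_\pi^0-X^0_{\tilde\pi}|\le4E$ gives
$$\big|1+(A/A')e^{-2\tau}\big|\le Ce^{-9n/10}/|A'|\le1/2 .$$
This forces $|A|\le Ce^{2n}|A'|$, and it confines $\tau$ to an interval of length at most $Ce^{-9n/10}/|A'|$. There are fewer than $2^l$ words $\tilde\omega'$ whose largest index of disagreement with $\omega'$ is $l$. For each of them, \eqref{eq:cantor} leaves at most $C(e^{2n+20l})^{1/20}$ choices of $\tilde\omega$. So the set of $\tau\in[n,n+1]$ where $d_\pi>0$ has measure at most
$$C\sum_{l\ge1}2^l\,e^{n/10+l}\,e^{-9n/10-20l}\le Ce^{-4n/5}.$$
Multiplying by $4E$ gives \eqref{eq:defect}.

\medskip\noindent\underline{Step 3:} \emph{Exact solutions.}
By \eqref{eq:defect} and symmetry, $d_\pi=X_\pi''-F(s,X_\pi)$ has norm at most $C$ in $L^1([-S,S])$. Let $\widetilde X_\pi$ be the solution of $y''=F(s,y)$ that agrees with $X_\pi$ at $\pm S$. It exists because $F$ is increasing in $y$, so that the action functional is convex and coercive. The difference $\Delta=\widetilde X_\pi-X_\pi$ satisfies $\Delta''=\tilde\kappa\Delta-d_\pi$ for some function $\tilde\kappa$ with values in $[a^2/4,4]$. Multiplying by $\Delta$ and integrating, we get
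$$\|\Delta\|_\infty^2\le C\int\big((\Delta')^2+\tilde\kappa\Delta^2\big)\le C\|d_\pi\|_1\|\Delta\|_\infty .$$
Thus $|\Delta|\le C$, and then the equation gives $|\Delta'|\le C$.

Let $\tau_0$ be a constant, to be chosen in Step 4. Let $\mathcal Y_\pi$ be the set of solutions with $\|y-\widetilde X_\pi\|_0<e^{-4\tau_0}$. By Gronwall's inequality they satisfy
\begin{equation}\label{eq:start}
\|y-X_\pi\|_s\le C\quad\text{for }|s|\le\tau_0,
\end{equation}
where $C$ does not depend on $\tau_0$.

\medskip\noindent\underline{Step 4:} \emph{Slow separation.}
Call $\omega$ \emph{good} if, for every $3\le j\le k/2$, the digits $\omega_{j+1},\dots,\omega_{2j}$ are not all equal. The proportion of good words is at least $1-\sum_{j\ge3}2^{1-j}=1/2$. Fix $\pi=(\omega,\omega')$ with $\omega$ good.

For $240\le\tau\le S$ put $j=\min\{\lfloor\tau/80\rfloor,k/2\}$. Read $\omega$ as the binary integer $\sum_{\omega_l=1}2^{l-1}$. Let $\omega^\pm$ be obtained by adding $\pm2^j$, and put $\pi^\pm=(\omega^\pm,\omega')$. Since $\omega$ is good, only digits of index at most $2j$ change. For these indices $\chi_l(s)=1$. Together with \eqref{eq:same}, this gives
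$$\pm(X_{\pi^\pm}-X_\pi)\ge2^j\varphi(s)\ge ce^{\tau/200},\qquad |V_{\pi^\pm}-V_\pi|\le3e^{40j-\tau}\le3e^{-\tau/2}.$$
Now $G$ is nondecreasing, $G(s,X_{\pi^+})\le V_{\pi^+}$, and $G(s,X_{\pi^-})=V_{\pi^-}-d_{\pi^-}$. Therefore
\begin{equation}\label{eq:flat}
|G(s,X_\pi+\Delta)-V_\pi|\le3e^{-\tau/2}+d_{\pi^-}(s)\qquad\text{whenever }|\Delta|\le ce^{\tau/200}.
\end{equation}
The pair $\pi^-$ is constant for $\tau\in[n,n+1)$. By \eqref{eq:defect}, the integral of the right side of \eqref{eq:flat} is at most $C$.

Let $y\in\mathcal Y_\pi$ and $\Delta=y-X_\pi$. Then $\Delta''=\kappa\Delta+G(s,X_\pi+\Delta)-V_\pi$. By \eqref{eq:growth}, \eqref{eq:start} and variation of constants,
\begin{equation}\label{eq:slow}
\|\Delta\|_{-\tau}\le C_1e^{a\tau}
\end{equation}
for $\tau\ge\tau_0$, as long as the condition in \eqref{eq:flat} has held since $\tau_0$. Here $C_1$ does not depend on $\tau_0$. Choose $\tau_0\ge240$ so that $C_1e^{a\tau}<ce^{\tau/200}$ for all $\tau\ge\tau_0$. By continuity, \eqref{eq:slow} then holds up to $\tau=S$.

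At $s=-S$ we have $\varphi'=\varphi$, hence $Y_\omega'=Y_\omega$, and $|Y_\omega|\le Cme^{-aS}$. So \eqref{eq:slow} shows that $y$ passes through the gate $\omega'$, for a suitable $C_0$.

Let $\mathcal Y$ be the union of the sets $\mathcal Y_\pi$ over the pairs of good words. By symmetry it satisfies (2). There are at least $m^2/4$ such pairs, and the initial data of each $\mathcal Y_\pi$ have area at least $c$. The initial data of the $X_\pi$ are at mutual distance at least $1$. By \eqref{eq:start}, each solution therefore belongs to at most $C$ of the sets $\mathcal Y_\pi$. This proves (1).
\end{proof}

\section{Sorting of geodesics}\label{sort}

In this section $g$ is a smooth negatively curved metric on $\HH$ that equals the hyperbolic metric outside a compact set. Its boundary at infinity is $\partial\HH$. Two distinct boundary points are joined by a unique $g$-geodesic, which depends continuously on them. We write $[I,J]_g$ for the set of $g$-geodesics going from $I$ to $J$.

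\begin{proposition}\label{prop:sort}
Let $I,J$ be disjoint closed arcs such that $g$ is hyperbolic on $H_J$. Divide $I$ into consecutive arcs $I_1,\dots,I_N$, and let $\eps\in(0,1/2)$. There exist a metric $g'$, a finite partition of $J$ into arcs $B$, and labels $i(B)\in\{1,\dots,N\}$, such that
\begin{enumerate}
\item $g'=g$ outside a compact subset of the interior of $H_J$;
\item on $H_J$, the metric $g'$ is $2$-bi-Lipschitz to $g$ and satisfies $|K+1|\le\eps$;
\item $\sum_B\sum_{i\ne i(B)}\big|[I_i,B]_{g'}\big|<\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $J\subset\R$. Let $\xi_0,\dots,\xi_N$ be the endpoints of the arcs $I_i$. Consider any metric satisfying (1) and (2). The geodesic from $\xi_i$ to $\eta\in J$ is eventually a hyperbolic geodesic, with some parameter $\sigma_i(\eta)$. These functions are continuous and, after reversing the numbering if necessary, $\sigma_0<\dots<\sigma_N$. The geodesics from $I_i$ to $\eta$ are those with $\sigma\in[\sigma_{i-1},\sigma_i]$. Put
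$$\rho=\sigma_N-\sigma_0,\qquad d\mu=\rho\,d\eta,\qquad t_i=\frac{\sigma_i-\sigma_0}{\rho},\qquad \mathcal V=\sum_i\int_Jt_i(1-t_i)\,d\mu .$$
The mass $\mu(J)$ is the flux of the geodesics from $I$ that enter $H_J$. It is the same for all the metrics under consideration.

If $i$ is the first index with $t_i(\eta)\ge1/2$, then at $\eta$
$$1-(t_i-t_{i-1})\le2t_i(1-t_i)+2t_{i-1}(1-t_{i-1}).$$
By uniform continuity, a fine partition can therefore be labelled so that the sum in (3) is at most $2\mathcal V+\eps/2$. Hence it suffices to prove the following claim.

\medskip\noindent\textbf{Claim.} \emph{If $\mathcal V\ge\eps/4$, then a further perturbation, keeping \textup{(1)} and \textup{(2)}, lowers $\mathcal V$ by a positive amount that depends only on $\eps$, $N$ and $\mu(J)$.}
\medskip

There are $\delta\in(0,1/2)$, depending only on these data, and an index $i$, such that the set $O=\{\delta<t_i<1-\delta\}$ has $\mu(O)\ge\delta$.

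We first describe an equation on $-1\le s\le0$. Let $h$ be a smooth function equal to $1$ on $[-\delta/4,\delta/4]$ and supported in $[-\delta/2,\delta/2]$. Let $\chi$ be as in Section \ref{tech}. For $t\in[\delta,1-\delta]$ put
$$y_t(s)=\big(t+\theta(1-\chi(s))\big)e^{-s},\qquad F_t(s,y)=y+(y_t''-y_t)\,h(y-y_t).$$
Here $\theta\in(0,\delta/4)$ is fixed, and so small that every $F_t$ has slopes in $[1-\eps/2,1+\eps/2]$. A solution of $y''=F_t(s,y)$ that comes in as $pe^{-s}+qe^s$ goes out as $\tilde pe^{-s}+\tilde qe^s$. For $|q|\le\delta/4$, the functions $qe^s$, $e^{-s}+qe^s$ and $y_t+qe^s$ are solutions. So for such $q$ the map $(p,q)\mapsto(\tilde p,\tilde q)$ satisfies
\begin{equation}\label{eq:scatter}
(0,q)\mapsto(0,q),\qquad(1,q)\mapsto(1,q),\qquad(t,q)\mapsto(t+\theta,q).
\end{equation}

Let $w\to0$. All the error terms below are uniform in $\eta_0$. For $\eta_0$ in a compact subset of the interior of $O$, use the frame
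$$\zeta\longmapsto\frac{\rho(\eta_0)}{w}\cdot\frac{\zeta-\eta_0}{1-\sigma_0(\eta_0)(\zeta-\eta_0)} .$$
In this frame, a geodesic with $\sigma$ bounded and $\eta-\eta_0=O(w^2)$ has
$$\frac pw=\frac{\sigma-\sigma_0(\eta_0)}{\rho(\eta_0)}+o(1),\qquad \frac qw=\frac{\rho(\eta_0)(\eta-\eta_0)}{w^2}+o(1).$$
Realize $F_{t_i(\eta_0)}$ at scale $w$, with $Z$ a large constant and with $|K+1|\le\eps$. The support of this perturbation tends to $\eta_0$, so it lies in a small half-plane where the present metric is hyperbolic. Let $Q$ be a large constant, and let $W$ be the interval $|\eta-\eta_0|\le Qw^2/\rho(\eta_0)$, which we call a \emph{cell}. By \eqref{eq:pq}, for every $\xi\in I$ the support lies strictly between the two geodesics that join $\xi$ to the endpoints of $W$.

Choose disjoint cells of total $\mu$-measure at least $\delta/2$, and perform all the corresponding perturbations. By the last observation their supports are disjoint, and the geodesics from $I$ to the endpoints of the cells do not change. So a ray coming from $I$ ends in a given cell after the perturbation if and only if it did so before, and then it meets no support belonging to another cell. Mark the new quantities with a tilde. It follows that $\tilde\mu(W)=\mu(W)$, and that the mean $\bar t_j$ of $\tilde t_j$ on $W$ for $\tilde\mu$ equals the mean of $t_j$ on $W$ for $\mu$. Outside the cells nothing changes. For every $j$ we get
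\begin{align*}
\int_W\tilde t_j(1-\tilde t_j)\,d\tilde\mu&=\bar t_j(1-\bar t_j)\mu(W)-\int_W(\tilde t_j-\bar t_j)^2d\tilde\mu\\
&=\int_Wt_j(1-t_j)\,d\mu+o(\mu(W))-\int_W(\tilde t_j-\bar t_j)^2d\tilde\mu .
\end{align*}
By Lemma \ref{lem:real} and Gronwall's inequality, \eqref{eq:scatter} holds for $(p,q)/w$ up to $o(1)$. Hence, on the central part of $W$ of relative length $\delta/(8Q)$, we have $\tilde\rho=\rho(\eta_0)+o(1)$ and $\tilde t_i=\bar t_i+\theta+o(1)$. For $j=i$ the last integral is therefore at least $(\theta^2\delta/(8Q)-o(1))\mu(W)$. Summing over the cells, we see that $\mathcal V$ decreases by at least $\theta^2\delta^2/(20Q)$ when $w$ is small. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We may assume that $\eps<1/2$. Starting from the hyperbolic metric, we construct metrics $g_n$ and successively finer partitions $\mathcal A_n$ of $\partial\HH$ into arcs. The mesh of $\mathcal A_n$ will tend to zero, and $g_n$ will be hyperbolic on $H_J$ for every $J\in\mathcal A_n$.

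A geodesic meets the interior of such a half-plane only if it has an endpoint in $J$. Consequently, if $I,B$ are disjoint unions of arcs of $\mathcal A_n$, the flux from $I$ to $B$ is not affected by changes of metric inside these half-planes.

Given $g_n$ and $\mathcal A_n$, apply Proposition \ref{prop:sort} to each $J\in\mathcal A_n$ in turn, taking for the $I_i$ the arcs of $\mathcal A_n$ that do not touch $J$. Do this with $|K+1|\le\eps$ and with errors in (3) of total size less than $2^{-n}$. Call the result $g_{n+1}$, and let $\mathcal A_{n+1}$ be a fine enough refinement of the labelled partitions.

The perturbations have disjoint supports that leave every compact set. So they define a smooth metric $g$ with $|K+1|\le\eps$, which is complete because it is bi-Lipschitz to the hyperbolic metric. By the observation above, the estimates (3) remain true for $g$. By the Borel--Cantelli lemma, for almost every $g$-geodesic and all large $n$, the backward endpoint lies in the arc of $\mathcal A_n$ that labels the forward endpoint. These arcs shrink to a point. This proves the first statement. The second follows because a flow line meets a strong stable leaf at most once.
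\end{proof}

\section{Return of mass}\label{return}

We now construct the mirror. The essential point is that the constant $c_0$ below does not depend on the arcs, however small $|I\times J|$ may be.

\begin{proposition}\label{prop:mirror}
There is $c_0>0$ with the following property. Let $I,J\subset\partial\HH$ be disjoint closed arcs. One can replace $H_J$ by another piece, without changing a neighbourhood of its boundary geodesic or of the endpoints of $J$, so that the resulting surface is admissible and the following holds. A subset of $I\times J$ of flux at least $c_0|I\times J|$ enters the new piece and then leaves it along reverses of geodesics of $I\times J$.
\end{proposition}

\begin{proof}
The statement is additive under subdivision of $J$. After subdividing and applying an isometry, we may assume that $I=\{|\xi|\ge1\}\cup\{\infty\}$ and $J\subset[-1/2,1/2]$. Then $|I\times J|\le3\operatorname{length}(J)$. We use the notation of Section \ref{ss:eq}, with $k$ large in terms of $J$. Put
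$$L=400k,\qquad w=e^{-L},\qquad T=\frac{k\log2}{2a}.$$
Thus $e^{aT}=\sqrt m$, and $S+1<L<T/2$.

\medskip\noindent\underline{Step 1:} \emph{The central part.}
Take a second hyperbolic plane $\HH'$, with a frame. In it, realize the function of Proposition \ref{prop:ode} at scale $w$, with $Z=e^{70k}$. In this proof Lemma \ref{lem:real} is always used with $\alpha=a^2/4$, $\beta=4$ and $\eps=\alpha/2$, so the curvature stays in $[-5,-10^{-9}]$.

Let $\Omega$ be the set of geodesics whose data at $s=0$ are $(x,u)=w(y(0),y'(0))$, with $y\in\mathcal Y$. Then
\begin{equation}\label{eq:omega}
|\Omega|\ge cm^2w^2 .
\end{equation}
By Gronwall's inequality, $(x,u)/w$ differs from $(y,y')$ on $[-S,S]$ by at most $Cw^2Z^3Se^{4S}=o(1)$. By \eqref{eq:pq} and \eqref{eq:gate}, each geodesic of $\Omega$ therefore arrives at $s=-S$ along a hyperbolic geodesic such that, for some $\omega$,
\begin{equation}\label{eq:arrive}
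|p-wb_\omega|\,e^S\le Cwe^{aS},\qquad|q|\,e^{-S}\le Cwme^{-aS}.
\end{equation}
Its reverse has the same property after the reflection $s\mapsto-s$.

\medskip\noindent\underline{Step 2:} \emph{The channels.}
For each $\omega$ consider the frame $\zeta_\omega=\zeta/(1-wb_\omega\zeta)$ of $\HH'$. Passing to it replaces $(p,q)$ by $(p-wb_\omega,\ q/(1-wb_\omega q))$. In this frame realize the linear function $\kappa(s)y$ on $[-T,-S-1]$ at scale $w$, with $Z(s)=C_2m\varphi(s)$ for a large constant $C_2$. The perturbation is supported in the \emph{channel}
$$-T\le s\le-S-1,\qquad|x|\le Cwme^{as}.$$
We call the half-plane $\{s\le-L\}$ of this frame the \emph{port} of the channel.

In the coordinate $1/\zeta=1/\zeta_\omega+wb_\omega$, the port is the half-disc of radius $w$ centred at $wb_\omega$. The channel lies within horizontal distance $Cwme^{-S}=o(w)$ of that point, and inside $|1/\zeta|<e^{-S}$. By \eqref{eq:cantor}, the points $wb_\omega$ are at least $e^{20}w$ apart. So the union of a channel and its port is disjoint from the other such unions, and from the central part. The reflection $s\mapsto-s$ of the original frame gives $m$ further channels and ports, disjoint from these, which we treat in the same way.

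Follow a geodesic of $\Omega$ backwards, in the frame $\zeta_\omega$ given by \eqref{eq:arrive}. At $s=-S-1$ it satisfies
$$(x,u)/w=(t,t)+O(e^{aS})\qquad\text{with }|t|\le Cme^{-aS}.$$
At that time $\varphi'=\varphi$. By \eqref{eq:growth}, the solution of $y''=\kappa y$ with these data is $O(m)\varphi$ plus a solution of size $O(e^{a|s|})$. For $s\ge-T$ we have $e^{a|s|}\le me^{as}$, so $\|y\|_s\le Cm\varphi(s)$. The errors in Lemma \ref{lem:real} change this solution by at most $O(w^2m^3Te^{aT})=o(1)$, again by \eqref{eq:growth}. If $C_2$ is large, the geodesic thus stays in the range of validity of that lemma. It reaches $s=-T$ with $|x|+|u|\le Cw\sqrt m$. So before that time it follows a hyperbolic geodesic with
\begin{equation}\label{eq:top}
|p|e^{T}+|q|e^{-T}\le C_3w\sqrt m .
\end{equation}

\medskip\noindent\underline{Step 3:} \emph{Gluing.}
Put $h=2C_3w\sqrt m$, $\lambda=he^{-T}$ and $d=C_4mw^2$, where $C_4$ is a large constant. Choose points $\eta_1,\dots,\eta_{2m}$ in the middle half of $J$, with spacing $d$, one for each channel. Map the frame of the $r$-th channel to $\HH$ by the isometry $\zeta\mapsto\eta_r+\lambda\zeta$. This sends the complement of the port to the half-disc of radius $\lambda e^L$ centred at $\eta_r$. As $\lambda e^L\le hw=o(d)$, these half-discs are disjoint.

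Remove the $2m$ half-discs from $\HH$, remove the $2m$ ports from $\HH'$, and glue the boundary geodesics by these isometries. The part of the $r$-th channel that lay in its port is carried to $\HH$, together with its metric. There it has height at most $h$, and its horizontal distance from $\eta_r$ is at most
$$\max_{s\ge-T}\ \lambda e^{-s}\,Cwme^{as}=Chw\sqrt m<d/4 ,$$
if $C_4$ is large. So the channels remain disjoint, they lie well inside $H_J$, and the glued metric is smooth.

By \eqref{eq:top}, a geodesic of $\Omega$ enters its channel along a geodesic of $\HH$ with $|\xi-\eta_r|\ge2$ and $|\eta-\eta_r|\le C_3hw\sqrt m<d/4$. This geodesic belongs to $I\times J$. The part of it in $H_J$ of height at most $h$ lies within horizontal distance $O(h^2)<d/4$ of $\eta$. So it meets no other channel and no other half-disc. The same is true for the reverses of the geodesics of $\Omega$. Thus all geodesics of $\Omega$ enter and leave as required.

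Finally, the middle half of $J$ contains at least $\operatorname{length}(J)/(8md)$ successive groups of $2m$ points with spacing $d$. Attach a separate copy of $\HH'$ to each group. The resulting surface is admissible. By \eqref{eq:omega}, the flux that is sent back is at least
$$cm^2w^2\cdot\frac{\operatorname{length}(J)}{8C_4m^2w^2}\ge c_0|I\times J| .\qedhere$$
\end{proof}

Combining the mirror with sorting, we can choose which geodesics return.

\begin{proposition}\label{prop:return}
Let $M$ be admissible, let $D$ be a core, and let $P\subset\cG(D)$ be measurable. For every $\eps>0$ there is an admissible surface $M'$, containing an isometric copy of a neighbourhood of $D$, with the following property. The set $R\subset\cG(D)$ of segments whose forward continuation in $M'$ comes back to $D$ satisfies
$$|R|\ge\tfrac12c_0|P|\qquad\text{and}\qquad|R\setminus P|<\eps .$$
\end{proposition}

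\begin{proof}
We may assume that $0<\eps<|P|/4$. Cut $\partial M$ into small arcs $J$, each inside the open arc of one of the half-planes defining $D$, so that the half-planes $H_J$ have disjoint interiors. The geodesics of $\cG(D)$ that end in $J$ come from outside the larger half-plane. So their coordinates form an open subset of a box $I\times J$, with $I$ disjoint from $J$.

Choose a finite union of coordinate rectangles $\widetilde P\subset\cG(D)$ with $|P\triangle\widetilde P|<\eps/2$. After subdividing the arcs $J$, we may assume that $\widetilde P\cap(I\times J)$ is the union of some of the boxes $I_i\times J$, where $I_1,\dots,I_N$ is a division of $I$ into arcs. Apply Proposition \ref{prop:sort} to these arcs and to the hyperbolic metric, and transfer the perturbation to $H_J\subset M$. Do this for all $J$, with total error less than $\eps/2$. Let $\mathcal J$ be the union of the arcs $B$ whose label is one of the boxes forming $\widetilde P$. In the perturbed surface:
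\begin{enumerate}
\item[(a)] the geodesics of $\cG(D)\setminus P$ that end in $\mathcal J$ have flux less than $\eps$;
\item[(b)] the geodesics of $\widetilde P$ that end in $\mathcal J$ have flux greater than $|P|-\eps$.
\end{enumerate}
The bound (b) remains true if, for each $B$, we count only the geodesics that come from the box $i(B)$. Near $B$ these are given by $\sigma_{i(B)-1}(\eta)\le\sigma\le\sigma_{i(B)}(\eta)$, and the two bounding functions are continuous. So we can find finitely many boxes $I'_r\times J'_r$, made of geodesics of $\cG(D)$ and of total flux at least $|P|/2$, where the arcs $J_r'\subset\mathcal J$ are disjoint and so small that the half-planes $H_{J'_r}$ are hyperbolic.

Apply Proposition \ref{prop:mirror} to each of these boxes, and call the result $M'$. A geodesic that leaves a mirror along the reverse of an element of $I'_r\times J'_r$ goes to $D$ without meeting another mirror. Hence $|R|\ge c_0|P|/2$. A geodesic that leaves $D$ and enters no mirror does not come back. So (a) gives $|R\setminus P|<\eps$.
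\end{proof}

\section{Ergodicity and entropy}\label{erg}

\subsection{Joining geodesics in pairs}\label{ss:join}
Let $M$ be admissible, let $D$ be a core, and let $A\subset\cG(D)$ be symmetric with $|A|>0$. No geodesic is its own reverse, so we can write $A=P\sqcup\iota P$ with $P$ measurable. Let $M'$ and $R$ be given by Proposition \ref{prop:return}.

A geodesic of $M'$ meets $D$ in a sequence of segments. A segment $\gamma$ has a successor exactly when $\gamma\in R$, and a predecessor exactly when $\iota\gamma\in R$. The successor map preserves flux. Put $\mathcal N=(R\setminus P)\cup\iota(R\setminus P)$. Call a segment \emph{exceptional} if it, its predecessor or its successor belongs to $\mathcal N$. The exceptional segments form a symmetric set of flux at most $6\eps$.

Suppose that $\gamma$ is not exceptional and has a successor $\gamma'$. Then $\gamma$ and $\iota\gamma'$ belong to $R$, and hence to $P$. So $\iota\gamma$ and $\gamma'$ do not belong to $P$, and hence not to $R$. The whole sequence is therefore $(\gamma,\gamma')$, and $\gamma'$ is not exceptional either. The case of a predecessor is the same. We conclude:
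\begin{equation}\label{eq:pairs}
\parbox{0.85\textwidth}{a geodesic of $M'$ that contains a nonexceptional segment meets $D$ either in that segment alone, or in exactly two segments, both nonexceptional and both in $A$.}
\end{equation}

Let $B\subset\cG(D)$ be a symmetric set that contains $A$ or is disjoint from it. Its \emph{descendant} $B'$ is the set of geodesics of $M'$ that contain a nonexceptional segment of $B$. By \eqref{eq:pairs}, the segments that $B'$ cuts on $D$ are exactly the nonexceptional segments of $B$. Taking descendants preserves symmetry, inclusion and disjointness, and $|B'|\le|B|$. For $A$ itself and small $\eps$ we have
\begin{equation}\label{eq:shrink}
|A'|\le|A|-(|R|-6\eps)\le(1-c_0/5)|A| .
\end{equation}
We call the passage from $M$ to $M'$ \emph{joining $A$}.

\subsection{Passing to the limit}
Start with $M_0=\HH$ and a core $D_0$. Given $M_n$ and $D_n$, obtain $M_{n+1}$ by joining some set $A_n\subset\cG(D_n)$. Let $D_{n+1}$ be a core of $M_{n+1}$ containing a ball that contains the $1$-neighbourhood of $D_n$. The union
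$$M_\infty=\bigcup_nD_n$$
is a complete connected smooth surface with $-5\le K\le-10^{-9}$.

Let $\Sigma_j$ be the set of unit vectors on $\partial D_j$ that point outwards. The length of a segment of $\cG(D_n)$ is integrable with respect to flux, and so is its number of visits to $\Sigma_j$ for $j\le n$. Hence, given $\eps_0\in(0,1]$, we can choose $\eps$ at step $n$ so small that
\begin{equation}\label{eq:small}
\parbox{0.85\textwidth}{the vectors tangent to exceptional segments have Liouville measure less than $\eps_02^{-n}$, and flux less than $\eps_02^{-n}$ in each $\Sigma_j$ with $j\le n$.}
\end{equation}

Let $B=B_n\subset\cG(D_n)$ be symmetric, and suppose that all its successive descendants $B_{n+1},B_{n+2},\dots$ are defined. This means that $A_i$ is contained in $B_i$ or disjoint from it, for every $i\ge n$. Let $B_\infty$ be the set of $v\in T^1M_\infty$ such that, for all large $i$, the geodesic of $M_i$ tangent to $v$ belongs to $B_i$.

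\begin{lemma}\label{lem:limit}
The set $B_\infty$ is invariant under the geodesic flow of $M_\infty$. Moreover:
\begin{enumerate}
\item The set $B_\infty\cap T^1D_n$ consists of the vectors tangent to $B$ that are not tangent to an exceptional segment at any step $i\ge n$.
\item If $|B_i|\to0$, then the flow is conservative on $B_\infty$.
\item If $A_i\cap B_i=\emptyset$ for all $i\geq n$, then every orbit in $B_\infty$ leaves every compact set forever in both directions.
\end{enumerate}
\end{lemma}

\begin{proof}
A compact geodesic arc of $M_\infty$ lies in $D_i$ for all large $i$, and is then an arc of $M_i$. This gives the invariance. Statement (1) follows from \eqref{eq:pairs} by induction.

For (2), fix $j$ and consider the vectors of $\Sigma_j\cap B_\infty$ that never come back to $D_j$ in $M_\infty$. They do not come back in $M_i$ either, for $i\ge j$, since a returning arc would lie in the core $D_i$. Thus they lie on distinct geodesics of $M_i$. For $i\ge\max\{j,n\}$ these geodesics belong to $B_i$, by (1) applied to $B_i$. So the vectors in question have flux at most $|B_i|$, which tends to zero. Hence almost every orbit in $B_\infty$ that meets $D_j$ meets it at arbitrarily large times. Such an orbit spends infinite time in $T^1D_{j+1}$, which has finite measure. This is impossible for almost every orbit of the dissipative part.

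In case (3), by \eqref{eq:pairs} no geodesic of $B_i$ with a nonexceptional segment is joined to another one. So for all large $i$ an orbit of $B_\infty$ meets $D_i$ in a single compact segment.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Choose disjoint symmetric sets $A,B\subset\cG(D_0)$ of positive flux. At each step join the current descendant of $A$. If $\eps_0$ is small, then $A_\infty$ and $B_\infty$ have positive measure, by \eqref{eq:small} and Lemma \ref{lem:limit}(1). The flow is conservative on $A_\infty$, by \eqref{eq:shrink} and Lemma \ref{lem:limit}(2). It is dissipative on $B_\infty$, by Lemma \ref{lem:limit}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eps_0=1$. As soon as $D_j$ is defined, choose an increasing sequence $(\cQ_{j,n})_n$ of finite partitions of $\Sigma_j$ that generates the Borel sets. We group the steps of the construction into finite \emph{rounds}.

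Suppose that a round begins at step $n$. The \emph{name} of a segment of $\cG(D_n)$ records, for each $j\le n$, the finite sequence of elements of $\cQ_{j,n}$ that it visits. There are countably many names. Divide $\cG(D_n)$, up to a null set, into finitely many symmetric \emph{classes} of positive flux, in such a way that:
\begin{enumerate}
\item[(a)] each class is contained in, or disjoint from, the current descendant of every class of an earlier round;
\item[(b)] the vectors of $T^1D_n$ tangent to any one class have Liouville measure less than $2^{-n}$;
\item[(c)] the unordered pair formed by the names of $\gamma$ and $\iota\gamma$ is constant on each class, except on some \emph{residual} classes, whose union meets each $\Sigma_j$ with $j\le n$ in a set of flux less than $2^{-n}$.
\end{enumerate}
Let $N$ be the number of classes. Join the descendants of these classes repeatedly, one class at a time and each at least once. By \eqref{eq:shrink}, after finitely many steps their total flux $\Phi$ satisfies
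\begin{equation}\label{eq:Phi}
\Phi\,(1+\log N)<2^{-n}.
\end{equation}
The round ends there. By (a), all descendants of all classes are defined. We show that $M=M_\infty$ has the required properties.

\medskip\noindent\emph{Conservativity.}
Let $B$ be a class of the round that begins at step $n$. At the end of any later round, its descendant is contained in the union of the descendants of the classes of that round. So $|B_i|\to0$, and the flow is conservative on $B_\infty$. By \eqref{eq:small} and Lemma \ref{lem:limit}(1), the sets $B_\infty$ of this round cover $T^1D_n$ up to measure $2^{1-n}$. Letting $n\to\infty$ proves (1).

\medskip\noindent\emph{Ergodic components.}
Suppose that the flow is ergodic on an invariant set $Y$ with $\cL(Y\cap T^1D_j)>0$. Consider a round that begins at a large step $n$. Then $Y$ meets one of its sets $B_\infty$ in positive measure, and so is contained in it up to a null set. By (b), we get $\cL(Y\cap T^1D_j)<2^{-n}$. This is false for large $n$, which proves (2).

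\medskip\noindent\emph{Entropy.}
Fix $j$, and let $\mathsf T$ be the first return map to $\Sigma_j$. It is defined almost everywhere, it is invertible, and it preserves the normalized flux. Consider a round that begins at step $n\ge j$ and produces the surface $M_{n'}$. Call $v\in\Sigma_j$ \emph{lost} if it is tangent to a residual class, or to an exceptional segment at some step $i\ge n$. The lost vectors have flux at most $3\cdot2^{-n}$. If $v$ is not lost, then all the segments that its geodesic in $M_{n'}$ cuts on $D_n$ belong to one class and contain no lost vector. They lie on one segment of $\cG(D_{n'})$, which is a geodesic arc of $M$.

Let $\cQ=\cQ_{j,r}$, with $r\le n$ fixed. Define three finite partitions of $\Sigma_j$ by attaching marks to vectors. In each of them the unmarked vectors form one element.
\begin{itemize}
\item In $\cR_1$, each lost vector is marked with its element of $\cQ$.
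\item In $\cR_2$, a vector that is not lost is marked if it is the first visit to $\Sigma_j$ of its segment of $\cG(D_{n'})$. The mark is its class.
\item In $\cR_3$, a vector that is not lost is marked if it is the first visit to $\Sigma_j$ of its segment of $\cG(D_n)$. The mark says which of the two names of its class this segment has.
\end{itemize}
The marks of $v,\mathsf T^{-1}v,\mathsf T^{-2}v,\dots$ determine the element of $\cQ$ that contains $v$. This is clear if $v$ is lost. Otherwise the most recent mark of $\cR_2$ gives the class, and the most recent mark of $\cR_3$ gives the name and the position of $v$ in it. Therefore
$$h(\mathsf T,\cQ)\le H(\cR_1)+H(\cR_2)+H(\cR_3).$$

Now let $n\to\infty$. The partitions $\cR_1$ and $\cR_3$ have a bounded number of elements. The marked vectors of $\cR_1$ have flux tending to zero. So do those of $\cR_3$, because for such a vector $v$ the compact arc from $\mathsf T^{-1}v$ to $v$ is not contained in $D_n$. The marked vectors of $\cR_2$ have flux at most $\Phi$ and carry at most $N$ different marks, so $H(\cR_2)\to0$ by \eqref{eq:Phi}. Hence $h(\mathsf T,\cQ_{j,r})=0$ for all $r$, and $\mathsf T$ has zero entropy.

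Finally, let $\Sigma$ be the set of unit vectors crossing a compact smooth curve, and choose $j$ so that the curve lies in the interior of $D_j$. Almost every orbit through $\Sigma$ meets $\Sigma_j$, because almost every geodesic of $M_j$ leaves $D_j$. By Abramov's formula for induced maps \cite{Ab}, the return map to $\Sigma\cup\Sigma_j$ has zero entropy, and then so does the return map to $\Sigma$. This proves (3).
\end{proof}

\section{Final remarks}\label{final}

In constant curvature, the geodesic flow is conservative exactly when Brownian motion is recurrent \cite{Su}. This criterion also fails under pinching alone.

\begin{proposition}
The surface of Theorem \ref{thm:main} can be chosen so that its Brownian motion is transient.
\end{proposition}

\begin{proof}
The arcs of the half-discs removed in Proposition \ref{prop:mirror} occupy a proportion $O(\lambda e^L/d)=o(1)$ of $J$. So we may arrange that the arcs removed from $\partial M_0=\partial\HH$ during the whole construction fill less than half of the circle, as seen from an interior point of $D_0$. The hyperbolic rays from this point to the remaining part of the circle survive in $M$. Along them the metric is $2$-bi-Lipschitz to the hyperbolic one, because the perturbations have disjoint supports. Let $f$ be a smooth compactly supported function on $M$ that equals $1$ on the initial unit intervals of these rays. On each ray, the Cauchy--Schwarz inequality gives
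$$\int_1^\infty|\partial_rf|^2\sinh r\,dr\ge\Big(\int_1^\infty\frac{dr}{\sinh r}\Big)^{-1}.$$
Integrating over the rays bounds the Dirichlet energy of $f$ from below. So $M$ has a compact set of positive capacity, which means that Brownian motion is transient.
\end{proof}

Conservative Gibbs measures of H\"older potentials are ergodic \cite[Chapter 5]{PPS}. Hence the Liouville measure in Theorem \ref{thm:main} is not the Gibbs measure of any H\"older potential. The paper \cite{RV} ends by asking whether equilibrium states can cease to be unique when the potential is merely continuous. Theorem \ref{thm:main} exhibits an infinite measure analogue of this for the geometric potential. It does not answer that question as posed, since we have not produced invariant probability measures.

Our surfaces have infinite area, and the construction uses the funnels at every step. It says nothing about finite area. The ratio between the curvature bounds in Theorems \ref{thm:main} and \ref{thm:mixed} has not been optimized. Sorting works with any pinching, but the mirror needs channels that expand much more slowly than the surface around them. We do not know whether the Hopf dichotomy holds when the curvature is close enough to $-1$. By Theorem \ref{thm:plane}, such pinching would not by itself give the absolute continuity on which Hopf's proof rests.

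\end{document}
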